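\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\title{Asymptotic limits for all global solutions\\ of degenerate Kirchhoff equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\Ah}{A^{1/2}}
\numberwithin{equation}{section}
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
$$\ep u''+|\Ah u|^{2\gamma}Au+u'=0,$$
where $A$ is any nonnegative self-adjoint operator and $\ep,\gamma>0$ are arbitrary. We prove that every global solution in the energy space that satisfies the energy inequality either converges exponentially or is asymptotic to a nonconstant solution of the equation with $\ep=0$. In the first case we find the optimal range of exponents. In the second case, if $A$ has compact resolvent, we obtain the renormalized limits that Ghisi found for small $\ep$. For general coercive operators and small $\ep$ we characterize the data for which these limits exist.

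We also show that global existence in $D(A)\times D(\Ah)$ fails without the smallness of $\ep$. For every unbounded $A$ and all $\ep,\gamma>0$ there are mildly degenerate data in this space for which $|Au|$ becomes unbounded in finite time.

\bigskip
\noindent{\bf Mathematics Subject Classification:} 35B40, 35B44, 35L80, 35L90.

\medskip
\noindent{\bf Key words:} degenerate Kirchhoff equations, slow and fast solutions, asymptotic profile, loss of derivatives.
\end{abstract}

\section{Introduction}

Throughout the paper $H$ is a real Hilbert space, with norm $|\cdot|$ and scalar product $\langle\cdot,\cdot\rangle$, and $A$ is a nonnegative self-adjoint operator on $H$ with dense domain. Given $\ep>0$ and $\gamma>0$, we study the problem
\begin{gather}
\ep u''(t)+|\Ah u(t)|^{2\gamma}Au(t)+u'(t)=0,\label{eq}\\
u(0)=u_0,\qquad u'(0)=u_1.\label{data}
\end{gather}
The model is the Dirichlet problem in an open set $\Omega\subseteq\re^n$ for
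\begin{equation}\label{pde}
\ep u_{tt}-\Big(\int_\Omega|\nabla u|^2\,dx\Big)^{\gamma}\Delta u+u_t=0,
\end{equation}
which describes a damped string or membrane with no tension at rest.

Most of the theory concerns data in $D(A)\times D(\Ah)$ with $\Ah u_0\neq0$ (the mildly degenerate case) and small $\ep$. Global existence in this regime is due to \textsc{Nishihara and Yamada} \cite{ny} for $\gamma\geq1$ and to \textsc{Ghisi} \cite{g06} for $\gamma<1$. Upper and lower decay estimates, also for noncoercive operators, can be found in \cite{gg08,ono}. In \cite{g11} \textsc{Ghisi} proved that $t^{1/(2\gamma)}(u,tu')$ has a nonzero limit, and computed its norm, when $\ep$ is small and $A$ is coercive with a basis of eigenvectors (Theorem~\ref{B} below). This led to the decay-error estimates of \cite{gg11,gg12}, again for small $\ep$ and under assumptions on the lowest frequency of the data.

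Much less is known when $\ep$ is not small. For $H=\re$, \textsc{Haraux} \cite{h} proved that a nonzero solution is either slow, of order $t^{-1/(2\gamma)}$, or fast, of order $e^{-t/\ep}$. \textsc{Ghisi, Gobbino and Haraux} \cite[Section 5.2]{ggh} extended this alternative to spaces of finite dimension, where (\ref{eq}) is semilinear. We are not aware of a classification in infinite dimension. Whether the smallness of $\ep$ is needed for global existence is stated as an open problem in \cite{gg11}. The recent blow-up example in \cite{gg26} concerns a nondegenerate equation with a specially designed nonlinearity and a forcing term.

We classify all global solutions, without assuming smallness, coercivity, existence of eigenvectors, nondegeneracy, or regularity beyond the energy space. Each nonconstant solution either converges exponentially or is asymptotic to a solution of
\begin{equation}\label{par}
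w'(t)+|\Ah w(t)|^{2\gamma}Aw(t)=0.
\end{equation}
The second behaviour is a quasilinear form of the diffusion phenomenon (see \cite{ch} for linear equations), and it yields the limits of \cite{g11}. We then show that two natural stronger statements are false. First, one cannot just delete the words ``for small $\ep$'' from the theorems of \cite{ny,g11}, because $|Au|$ may become unbounded in finite time. Second, in infinite dimension fast solutions need not be of order $e^{-t/\ep}$.

The main difficulty is that the energy gives no control on the derivative of the coefficient $|\Ah u|^{2\gamma}$. We avoid this derivative by subtracting from the energy of $u$ the \emph{nonlinear} energy of its low frequency part. For slow solutions the resulting flux towards high frequencies is eventually nonpositive, so it can be discarded.

Section~\ref{sec:stat} contains notation, the previous results and our statements. Section~\ref{sec:proofs} starts with the linear estimates and with a decomposition of $u$, and then gives the proofs of the theorems.

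\section{Statements}\label{sec:stat}

\subsection{Notations and preliminaries}

For a Borel set $J\subseteq[0,+\infty)$, let $\Pi_J$ be the corresponding spectral projection of $A$. The \emph{spectral support} of $v\in H$ is the support of the measure $\mu_v(J)=|\Pi_Jv|^2$. We set $\Phi(s)=s^{\gamma+1}/(\gamma+1)$ and
$$\sigma(t)=|\Ah u(t)|^2,\quad b(t)=\sigma(t)^\gamma,\quad B(t)=\int_0^tb(s)\,ds,\quad E(t)=\ep|u'(t)|^2+\Phi(\sigma(t)).$$

A global \emph{energy solution} is a function $u\in C^0([0,+\infty);D(\Ah))\cap C^1([0,+\infty);H)$ that satisfies (\ref{eq}) weakly, that is when tested against vectors of $D(\Ah)$, and such that
\begin{equation}\label{ei}
E(t)+2\int_s^t|u'(\tau)|^2\,d\tau\leq E(s)\qquad\text{for } 0\leq s\leq t.
\end{equation}
A \emph{strong solution} is a solution of class $C^0$ in $D(A)$, $C^1$ in $D(\Ah)$ and $C^2$ in $H$. Strong solutions satisfy (\ref{ei}) with equality, so they are energy solutions. The component of $u$ in $\ker A$ converges to
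$$u_*:=\Pi_{\{0\}}(u_0+\ep u_1),$$
which is zero when $A$ is injective.

We recall the next two results for comparison. They are not used in the proofs.

\begin{thmbibl}[\cite{ny,g06,gg08}; see \cite{g11}]\label{A}
Let $A$ be coercive, let $(u_0,u_1)\in D(A)\times D(\Ah)$ and $u_0\neq0$. For small $\ep$, problem (\ref{eq})--(\ref{data}) has a unique global strong solution, and $|\Ah u|^2$ and $|Au|^2$ lie between two positive multiples of $(1+t)^{-1/\gamma}$.
\end{thmbibl}

\begin{thmbibl}[\cite{g11}]\label{B}
Assume in addition that $H$ has a countable basis of eigenvectors of $A$, and that $\nu^2$ is the least eigenvalue present in $(u_0,u_1)$. For small $\ep$ there is $u_\infty\in\ker(A-\nu^2)$, with $|u_\infty|^2=\nu^{-2}(2\gamma\nu^2)^{-1/\gamma}$, such that
$$t^{1/(2\gamma)}\big(u(t),tu'(t)\big)\to\big(u_\infty,-u_\infty/(2\gamma)\big)\quad\text{in }D(A)\times D(\Ah).$$
Moreover $e^{2\gamma\nu^2B(t)}$ is comparable with $1+t$, and $|u''(t)|=O(t^{-2-1/(2\gamma)})$.
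\end{thmbibl}

\subsection{Statements}

From now on $A\geq 0$, $\gamma>0$ and $\ep>0$ are arbitrary unless we say otherwise. Limits are taken as $t\to+\infty$.

\begin{thm}[Slow-fast alternative]\label{t1}
Let $u$ be a nonconstant global energy solution of (\ref{eq}). Then exactly one of the following holds.
\begin{enumerate}
\item ($u$ is \emph{fast}.) There are $K_1,K_2>0$ such that, for all $t\geq0$, we have $|u(t)-u_*|^2\leq K_2E(t)$ and
\begin{equation}\label{fast}
K_1e^{-2t/\ep}\leq E(t)\leq K_2e^{-k_*t/\ep},\qquad\text{where } k_*:=\frac{2(\gamma+1)}{\gamma+2}.
\end{equation}
\item ($u$ is \emph{slow}.) There is a nonconstant solution $w$ of (\ref{par}), with values in the range of $\Pi_{(0,N]}$ for some $N$, such that
\begin{equation}\label{slow}
|\Ah(u-w)|=o\big(|\Ah w|\big),\qquad |u'-w'|=o\big(t^{-1/2}|\Ah w|^{\gamma+1}\big).
\end{equation}
\end{enumerate}
\end{thm}

For a slow solution we consider the renormalized functions
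$$x(t)=t^{1/(2\gamma)}(u(t)-u_*),\qquad y(t)=t^{1+1/(2\gamma)}u'(t).$$

\begin{thm}[Asymptotic limits]\label{t2}
For every slow solution there is $\nu\geq0$, with $\nu^2$ in the spectrum of $A$, such that
\begin{equation}\label{tb}
\frac1{t\,b(t)}\to2\gamma\nu^2.
\end{equation}
Moreover the following hold.
\begin{enumerate}
\item If $\nu>0$, then
\begin{equation}\label{norms}
|x(t)|^2\to\frac1{\nu^2(2\gamma\nu^2)^{1/\gamma}},\qquad y(t)+\frac{x(t)}{2\gamma}\to0\quad\text{in }H,
\end{equation}
and exactly one of the following cases occurs:
\begin{itemize}
\item[(a)] $(x,y)\to(u_\infty,-u_\infty/(2\gamma))$ in $D(\Ah)\times H$ for some nonzero $u_\infty\in\ker(A-\nu^2)$, and $t^{-1}e^{2\gamma\nu^2B(t)}$ has a finite positive limit;
\item[(b)] $x(t)\to0$ weakly in $H$, so that $x(t)$ has no strong limit point.
\end{itemize}
\item If $\nu^2$ is isolated in the spectrum, in particular if $A$ has compact resolvent, then $\nu>0$ and case (a) occurs.
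\item Fix $(u_0,u_1)\in D(\Ah)\times H$, not both in $\ker A$, and define $\nu_0\geq0$ by
$$\nu_0^2=\inf\big\{\lambda>0:(\Pi_{(0,\lambda]}u_0,\Pi_{(0,\lambda]}u_1)\neq(0,0)\big\}.$$
For small $\ep$, every global energy solution with these data is slow and has $\nu=\nu_0$. If $\nu_0>0$, it falls in case (a) if and only if $(\Pi_{\{\nu_0^2\}}u_0,\Pi_{\{\nu_0^2\}}u_1)\neq(0,0)$.
\end{enumerate}
\end{thm}

For strong solutions the limits hold in the norms of Theorem~\ref{B}, unless these norms tend to infinity faster than every power of $t$.

\begin{thm}[Stronger norms]\label{t3}
Let $u$ be a slow strong solution with $\nu>0$. Assume that
\begin{equation}\label{growth}
\liminf_{t\to+\infty}t^{-m}\big(|Au(t)|+|\Ah u'(t)|\big)<+\infty\quad\text{for some }m,
\end{equation}
which is true in particular if $|Au|$ is bounded. Then $x-t^{1/(2\gamma)}w\to0$ in $D(A)$, $y+x/(2\gamma)\to0$ in $D(\Ah)$, and
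\begin{equation}\label{second}
t^{2+1/(2\gamma)}u''(t)-\frac{2\gamma+1}{4\gamma^2}\,x(t)\to0\quad\text{in }H.
\end{equation}
In case (a) the pair $(x,y)$ converges in $D(A)\times D(\Ah)$.
\end{thm}

For analytic data of any size, neither global existence nor (\ref{growth}) has to be assumed.

\begin{thm}[Analytic data]\label{t4}
Let $u_0,u_1\in D(\exp(r\Ah))$ for some $r>0$. Then (\ref{eq})--(\ref{data}) has a global energy solution. Every such solution is strong and satisfies (\ref{growth}). If it is fast, there is $g\neq0$ such that $e^{t/\ep}(u-u_*,\ep u')\to(g,-g)$ in $D(A^\alpha)\times D(A^\alpha)$ for every $\alpha\geq0$.
\end{thm}

The last two results are the counterexamples.

\begin{thm}[Blow-up]\label{t5}
Let $A$ be unbounded. For all $\ep,\gamma>0$ there are $T>0$ and a strong solution $u$ of (\ref{eq}) on $[0,T)$ such that $\Ah u(t)\neq0$ on $[0,T)$ and
$$\lim_{t\to T^-}|\Ah u(t)|=0,\qquad\limsup_{t\to T^-}|Au(t)|=+\infty.$$
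No global strong solution has the same initial data.
\end{thm}

\begin{prop}[Intermediate rates]\label{p:ex}
Let $\ep,\gamma>0$ and $k\in(k_*,2)$. There are a coercive operator with compact resolvent and a nonzero global energy solution with $E(t)=E(0)e^{-kt/\ep}$. This solution is strong if $\gamma<1/2$ and $k$ is close enough to $2$.
\end{prop}

We add some comments.
\begin{itemize}
\item Theorems~\ref{t2} and~\ref{t3}, applied to the solutions of Theorem~\ref{A}, give Theorem~\ref{B} and turn its last two estimates into limits. Unlike \cite{g11}, we do not track the dependence of the constants on $\ep$.
\item The explicit constant of Theorem~\ref{B} is correct for every coercive operator, but the strong limit may fail to exist. For $A=1-\Delta$ on $\re^n$, all slow solutions fall in case (b).
\item By Proposition~\ref{p:ex}, neither exponent in (\ref{fast}) can be improved. The examples are explicit. For instance, for a suitable $c>0$, the function $c\,(e^{-4t/5}-\xi^2)_+^{3/4}$ solves (\ref{pde}) for $\xi\in(-1,1)$ with $\ep=\gamma=1$, and its energy is a multiple of $e^{-8t/5}$.
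\item Theorem~\ref{t5} uses the degeneracy of the equation and the limited regularity of the data. It does not decide global existence for nondegenerate equations or for smooth data. We do not know whether all data in $D(\Ah)\times H$ have a global energy solution, nor whether (\ref{growth}) can fail for a slow strong solution.
\end{itemize}

\section{Proofs}\label{sec:proofs}

If $u$ solves (\ref{eq}), then
\begin{equation}\label{scale}
\widetilde u(t)=\ep^{1/(2\gamma)}\big(u(\ep t)-u_*\big)
\end{equation}
solves (\ref{eq}) with $\ep=1$, and has energy $\ep^{1+1/\gamma}E(\ep t)$. The same scaling preserves (\ref{par}) and the limits of $x$ and $y$. We therefore assume that
$$\ep=1,\qquad u_*=0,$$
except in the proof of statement 3 of Theorem~\ref{t2}. The letters $c$ and $C$ denote positive constants independent of $t$ and of the spectral variable $\lambda$. Differential inequalities for continuous functions are meant in the sense of distributions.

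\subsection{Linear equations and estimates}

Let $b\geq0$ be any continuous function, let $B(t)=\int_0^tb$, and consider for $\lambda\geq0$ the scalar equation
\begin{equation}\label{ode}
Y''+Y'+\lambda b(t)Y=0.
\end{equation}
We call a pair $(N,T)$, with $N>0$ and $T\geq 0$, \emph{admissible} if $Nb(t)\leq1/8$ for all $t\geq T$.

\begin{lemma}\label{l:ric}
Let $(N,T)$ be admissible. There are continuous functions $p,q$ on $[T,+\infty)\times[0,N]$, with $0\leq p\leq1/4$, $3/4\leq q\leq1$, $p(T,\lambda)=0$ and $q(t,0)=1$, such that
$$S(t,\lambda)=\exp\Big(-\int_T^tp(s,\lambda)\,ds\Big),\qquad F(t,\lambda)=\exp\Big(-\int_T^tq(s,\lambda)\,ds\Big)$$
solve (\ref{ode}). If $Q(t,\lambda)=\int_T^tp(s,\lambda)^2ds$, then
\begin{gather}
\lambda\int_T^te^{s-t}b(s)\,ds\leq p(t,\lambda)\leq\lambda\int_T^te^{3(s-t)/4}b(s)\,ds,\label{pb}\\
S=\exp\big(-\lambda(B(t)-B(T))+p-Q\big),\label{Sf}\\
e^{-4\lambda B(t)/3}\leq S(t,\lambda)\leq Ce^{-\lambda B(t)}.\label{Sb}
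\end{gather}
\end{lemma}

\begin{proof}
Consider the equations
\begin{equation}\label{pint}
p(t,\lambda)=\int_T^te^{s-t}(p^2+\lambda b)\,ds,\qquad z(t,\lambda)=\int_t^{+\infty}e^{t-s}(z^2+\lambda b)\,ds.
\end{equation}
Both right-hand sides are contractions on the set of continuous functions with values in $[0,1/4]$. Let $p$ and $z$ be the fixed points, and let $q=1-z$. Then $p$ and $q$ solve $r'=r^2-r+\lambda b$, so $S$ and $F$ solve (\ref{ode}). The inequalities $p'+3p/4\leq\lambda b\leq p'+p$ give (\ref{pb}). Integrating the equation for $p$ we get (\ref{Sf}). This implies (\ref{Sb}), because $0\leq Q\leq\frac14\int_T^tp$.
\end{proof}

The next lemma is the approximated energy estimate of \textsc{Colombini, De Giorgi and Spagnolo} \cite{cds}. Let $Y_0$ and $Y_1$ be the solutions of (\ref{ode}) with data $(1,0)$ and $(0,1)$ at $t=0$.

\begin{lemma}\label{l:cds}
For $i=0,1$ and every $\eta>0$ the following hold.
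\begin{enumerate}
\item If $b\leq a$ on $[0,T]$ for a constant $a>0$, then $|Y_i|+|Y_i'|\leq C\sqrt{1+\lambda}\,e^{T\sqrt{\lambda a}/2}$ on $[0,T]$, where $C$ depends only on $a$ and $T$.
\item On every compact interval, $|Y_i|+|Y_i'|\leq Ce^{\eta\sqrt\lambda}$.
\item Let $a\in C^1([T,+\infty))$ be positive and nonincreasing, with $|a-b|/\sqrt a$ integrable. Then $\sqrt{\lambda a(t)}\,|Y_i|+|Y_i'|\leq Ce^{\eta\sqrt\lambda}$ for all $t\geq T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any positive $a\in C^1$, the function $\mathcal E=|Y_i'|^2+\lambda aY_i^2$ satisfies
$$\mathcal E'\leq\Big(\sqrt\lambda\,\frac{|a-b|}{\sqrt a}+\frac{\max\{a',0\}}a\Big)\mathcal E.$$
A constant $a$ gives statement 1. For statement 2 take $a$ with $\delta\leq a-b\leq2\delta$ and $\delta$ small, so that $|a-b|/\sqrt a\leq2\sqrt\delta$. In both cases $Y_i$ is estimated by integrating $Y_i'$. For statement 3 choose $T'\geq T$ with $\int_{T'}^{+\infty}|a-b|/\sqrt a\leq\eta/2$. Then use statement 2, with $\eta/2$, up to time $T'$, and the differential inequality afterwards.
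\end{proof}

The third lemma concerns the backward equation near a zero of the coefficient. Both the loss of derivatives at such a point and the division into two zones used below are classical for linear weakly hyperbolic equations (see \cite{yag}). We set
$$\omega=\frac{\gamma}{\gamma+1},\qquad t_\lambda=\lambda^{-1/(2\gamma+2)}\in(0,+\infty],$$
so that $\lambda t_\lambda^2=\lambda^\omega$ for $\lambda>0$.

\begin{lemma}\label{l:deg}
Let $0<\delta\leq\min\{1,\gamma/6\}$. Let $b=\sigma^\gamma$, where $\sigma\in C^1([0,\delta])$, $\sigma(0)=0$ and $t\leq\sigma'(t)\leq3t$. Let $Y(t,\lambda)$ solve
\begin{equation}\label{back}
Y''-Y'+\lambda b(t)Y=0,\qquad Y(0)=0,\quad Y'(0)=1.
\end{equation}
There are $C,\eta>0$, depending only on $\gamma$, such that for $t\in(0,\delta]$
\begin{align}
|Y'-1|+|Y/t-1|&\leq C(t+\lambda t^{2\gamma+2})&&\text{if }t\leq t_\lambda,\label{d1}\\
Y^2+|Y'|^2/(\lambda b)&\leq Ct_\lambda^2\,(t_\lambda/t)^\eta&&\text{if }t\geq t_\lambda,\label{d2}\\
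|Y|\leq Ct,\qquad|YY'|&\leq Ct(1+\lambda)^{\omega/2}&&\text{in both cases.}\label{d3}
\end{align}
\end{lemma}

\begin{proof}
We have $t^2/2\leq\sigma\leq3t^2/2$, and hence $2\gamma/3\leq tb'/b\leq6\gamma$. From $Y'=1+\int_0^t(Y'-\lambda bY)$, the function $M(t)=\max_{[0,t]}|Y'|$ satisfies $M(t)\leq1+\int_0^t(1+\lambda sb(s))M(s)\,ds$. So $M\leq C$ for $t\leq t_\lambda$, and the same integral equation gives (\ref{d1}).

For $t\geq t_\lambda$ set $X=|Y'|^2/(\lambda b)$, $G=X+Y^2$ and $J=YY'/(\lambda tb)$. By (\ref{d1}) we have $G(t_\lambda)\leq Ct_\lambda^2$. Moreover $|J|\leq C(t_\lambda/t)^{\gamma+1}G$, and
$$G'=-\Big(\frac{b'}b-2\Big)X\leq-\frac{\gamma}{3t}X,\qquad J'=\frac{X-Y^2}t+\Big(1-\frac1t-\frac{b'}b\Big)J.$$
Thus $G$ is nonincreasing, and $\widehat G=G+\gamma J/6$ satisfies $t\widehat G'\leq-\gamma G/6+C|J|$. When $t/t_\lambda$ exceeds a constant depending on $\gamma$, we obtain $G/2\leq\widehat G\leq2G$ and $t\widehat G'\leq-\gamma\widehat G/24$. This proves (\ref{d2}) with $\eta=\gamma/24$.

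Finally, (\ref{d3}) follows from (\ref{d1}) when $t\leq t_\lambda$. When $t\geq t_\lambda$ it follows from (\ref{d2}), since $|YY'|\leq\sqrt{\lambda b}\,G\leq C\sqrt\lambda\,t_\lambda\,t$.
\end{proof}

\subsection{The first order problem}

Let $\varphi\neq0$ lie in the range of $\Pi_{(0,N]}$, and let $\nu^2$ be the minimum of its spectral support. The solution of (\ref{par}) with $w(0)=\varphi$ is
$$w(t)=e^{-\beta(t)A}\varphi,\qquad\text{where}\quad\beta'=|\Ah e^{-\beta A}\varphi|^{2\gamma},\quad\beta(0)=0.$$
The function $\beta$ is an increasing diffeomorphism of $[0,+\infty)$. We set
$$\kappa(t)=\beta'(t)=|\Ah w(t)|^{2\gamma},\qquad\ell(t)=t\kappa(t).$$

\begin{lemma}\label{l:par}
The function $\kappa$ is decreasing, $\ell$ is nondecreasing, and $1/\ell\to2\gamma\nu^2$. Moreover $|(A-\nu^2)w|=o(|w|)$, and for all $j\geq0$ and $t>0$
\begin{equation}\label{mom}
\ell(t)^j|A^{j+1/2}w(t)|\leq C_j|\Ah w(t)|,\qquad\int_0^t\kappa(s)^2\,ds\leq2\kappa(0)\ell(t).
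\end{equation}
\end{lemma}

\begin{proof}
We have $(1/\kappa)'=2\gamma|Aw|^2/|\Ah w|^2$. The quotient is the mean of $\lambda$ for the probability measure proportional to $\lambda e^{-2\lambda\beta}d\mu_\varphi$. Its derivative with respect to $\beta$ is minus twice the variance. As $\beta\to+\infty$ these probability measures concentrate at $\nu^2$, and so do those proportional to $e^{-2\lambda\beta}d\mu_\varphi$. Hence $1/\kappa$ is positive, increasing and concave, with $(1/\kappa)'\to2\gamma\nu^2$. This proves all the claims except (\ref{mom}).

By monotonicity, $\beta(t)-\beta(t/2)\geq\ell(t)/2$ and $\kappa(t/2)\leq2\kappa(t)$. Therefore
$$|A^{j+1/2}w(t)|\leq\sup_{\lambda\geq0}\big(\lambda^je^{-\lambda\ell(t)/2}\big)\,|\Ah w(t/2)|\leq C_j\ell(t)^{-j}|\Ah w(t)|.$$
For the last estimate, use that $\kappa(s)\leq\min\{\kappa(0),\ell(t)/s\}$ for $s\leq t$.
\end{proof}

\subsection{A decomposition of $u$}

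Let $u$ be a global energy solution. For $N>0$ we set
$$V_N=\Pi_{[0,N]}u,\qquad U_N=u-V_N,\qquad\sigma_N=|\Ah V_N|^2,\qquad\rho_N=|\Ah U_N|^2.$$
The function $V_N$ is of class $C^2$ and solves $V_N''+V_N'+bAV_N=0$. The identity
\begin{equation}\label{vir}
\Big(\langle z,z'\rangle+\frac12|z|^2\Big)'=|z'|^2-b|\Ah z|^2
\end{equation}
holds for $z=V_N$. Letting $N\to+\infty$ in its integrated form, we see that it holds for $z=u$, and hence for $z=U_N$.

By (\ref{ei}), $|u'|^2$ is bounded and integrable. Since $\langle u,u'\rangle+|u|^2/2\geq-|u'|^2/2$, identity (\ref{vir}) shows that $\sigma^{\gamma+1}$ is integrable. So $E$ is integrable and nonincreasing, whence
$$E(t)\to0,\qquad b(t)\to0,\qquad B(t)=o(t).$$
In particular every $N$ belongs to an admissible pair $(N,T)$. For such a pair, Lemma~\ref{l:ric} gives
\begin{equation}\label{dec}
V_N(t)=S(t,A)f+F(t,A)g\qquad\text{for }t\geq T,
\end{equation}
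where
\begin{equation}\label{fg}
g=-q(T,A)^{-1}V_N'(T),\qquad f=V_N(T)+q(T,A)^{-1}V_N'(T).
\end{equation}
Note that $\Pi_{\{0\}}f=\Pi_{\{0\}}(u(T)+u'(T))=u_*=0$. Since $S\geq e^{-(t-T)/4}$ and $F\leq e^{-3(t-T)/4}$, for every Borel set $J\subseteq[0,N]$ we have
\begin{equation}\label{null}
\Pi_Jf=0\quad\Longleftrightarrow\quad|\Pi_Ju(t)|=O(e^{-3t/4}).
\end{equation}
The condition on the right does not depend on the admissible pair.

The next proposition controls the high frequencies. It is the main nonlinear step.

\begin{prop}\label{p:tail}
Assume that $f\neq0$ for some admissible pair $(N_0,T_0)$, and let $N\geq N_0$. Then $\sigma_N'/\sigma_N\to0$, and for large $t$
\begin{gather}
\sigma_N(t)\geq ce^{-3N_0B(t)},\qquad e^{-3\gamma N_0B(t)}\leq C/t,\qquad\sigma_N'(t)\leq0,\label{low}\\
|U_N'(t)|^2+|U_N(t)|^2+\rho_N(t)\leq Ce^{-NB(t)/(2\gamma+2)}.\label{tail}
\end{gather}
Consequently, for every $m>0$ and all sufficiently large $N$,
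\begin{equation}\label{tail2}
|U_N'|+|U_N|+|\Ah U_N|=O\big(t^{-m}\sigma_N^{\,m}\big).
\end{equation}
\end{prop}

\begin{proof}
\textsc{Proof of (\ref{low}).} Use (\ref{dec}) and (\ref{Sb}) for the pair $(N_0,T_0)$. Since $\Ah f\neq0$ and $B(t)=o(t)$, we get $\sigma_N\geq\sigma_{N_0}\geq ce^{-3N_0B}$ for large $t$. Hence $b\geq ce^{-3\gamma N_0B}$, that is $(e^{3\gamma N_0B})'\geq c$. This gives the second inequality.

Now take an admissible pair $(N,T)$. The corresponding $f$ is nonzero by (\ref{null}). By (\ref{dec}), writing $S$ and $p$ for $S(t,A)$ and $p(t,A)$,
$$\sigma_N=|\Ah Sf|^2+O(e^{-3t/4}),\qquad\sigma_N'=-2\langle ASf,pSf\rangle+O(e^{-3t/4}).$$
By (\ref{pb}) we have $p\to0$ uniformly in $\lambda$, so $\sigma_N'/\sigma_N\to0$. Restricting the first integral in (\ref{pb}) to $[t-1,t]$, we also get $p(t,\lambda)\geq c\lambda e^{-3\gamma N_0B(t)}$ for large $t$. Therefore
$$\langle ASf,pSf\rangle\geq c\,|Af|^2e^{-3(\gamma N_0+N)B(t)}.$$
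Since $B(t)=o(t)$, this term dominates the remainder, and $\sigma_N'\leq0$ for large $t$.

\textsc{Proof of (\ref{tail}).} The equation for $V_N$ gives
$$\big(|V_N'|^2+\Phi(\sigma_N)\big)'=-2|V_N'|^2-(b-\sigma_N^\gamma)\sigma_N'.$$
We subtract this from (\ref{ei}). With $W=\Phi(\sigma)-\Phi(\sigma_N)$ we obtain, for large $t$,
$$\big(|U_N'|^2+W\big)'\leq-2|U_N'|^2+(b-\sigma_N^\gamma)\sigma_N'\leq-2|U_N'|^2,$$
because $b\geq\sigma_N^\gamma$ and $\sigma_N'\leq0$. By (\ref{vir}), the function
$$L=|U_N'|^2+W+\langle U_N,U_N'\rangle+\frac12|U_N|^2$$
then satisfies $L'\leq-|U_N'|^2-b\rho_N$. The convexity of $\Phi$ gives $\Phi(\rho_N)\leq W\leq b\rho_N$. Since $|U_N|^2\leq\rho_N/N$ and $Nb\leq1/8$, we have
$$\frac12|U_N'|^2+\Phi(\rho_N)\leq L\leq2|U_N'|^2+\frac2N\rho_N.$$
Hence $L'\leq-NbL/2$, so that $L\leq Ce^{-NB/2}$. This proves (\ref{tail}). Estimate (\ref{tail2}) follows from (\ref{tail}) and the first two inequalities in (\ref{low}).
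\end{proof}

\subsection{Proof of Theorem \ref{t1}}

The two alternatives exclude each other, because (\ref{slow}) and Lemma~\ref{l:par} give $b(t)\geq c/t$ for large $t$. We show that $u$ is fast if $f=0$ for every admissible pair, and slow otherwise.

\subsubsection*{The case where $f=0$ for every admissible pair}

\paragraph{Step 1. Lower bound and estimate of $|u|$.}
Choose an admissible pair such that $V_N$ is not identically zero. Then $g\neq0$, and (\ref{dec}) gives $|u'(t)|\geq\frac34e^{-(t-T)}|g|$ for $t\geq T$. Since $E$ is nonincreasing, the lower bound in (\ref{fast}) follows.

Now let $T\geq0$ be arbitrary, and define $N$ by $1/N=8((\gamma+1)E(T))^{\gamma/(\gamma+1)}$. The pair $(N,T)$ is admissible. From $f=0$ and (\ref{fg}) we get $|V_N(T)|\leq\frac43|u'(T)|$, while $|U_N(T)|^2\leq\sigma(T)/N\leq8(\gamma+1)E(T)$. Therefore
\begin{equation}\label{uE}
|u(t)|^2\leq CE(t)\qquad\text{for all }t\geq0.
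\end{equation}

\paragraph{Step 2. Exponents below $k_*$.}
For real $a$ and $d$, let $L=E+a\langle u,u'\rangle-d|u|^2$. By (\ref{uE}) we have $|L|\leq CE$. By (\ref{ei}) and (\ref{vir}), for every real $k$,
\begin{multline}\label{Lk}
L'+kL\leq-(2-k-a)|u'|^2-\big(2d+a(1-k)\big)\langle u,u'\rangle-kd|u|^2\\
-\Big(a-\frac k{\gamma+1}\Big)\sigma^{\gamma+1}.
\end{multline}
For $a=1$, $d=-1/2$ and $k=0$ we find $L'\leq-E$ and $L\geq E/2$. Hence $E$ decays exponentially, and
$$k_0:=\sup\Big\{k:\int_0^{+\infty}e^{kt}E(t)\,dt<+\infty\Big\}>0.$$

Assume that $k_0<k_*$. Then we can choose $a$ with $k_0/(\gamma+1)<a<\min\{k_0,2-k_0\}$. Take $d=a|1-k_0|/2$ if $k_0\neq1$, and $d=(1-a)/2$ if $k_0=1$. In every case
$$\big(2d+a(1-k_0)\big)^2<4(2-k_0-a)k_0d.$$
Indeed this is immediate for $k_0\geq1$, and for $k_0<1$ it is equivalent to $a<k_0$. So for $k=k_0$ the right-hand side of (\ref{Lk}) is at most $-2\delta E$ for some $\delta>0$. Since $|L|\leq CE$, there is $\eta>0$ such that
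$$L'+kL\leq-\delta E\qquad\text{for }k=k_0\pm\eta.$$
With $k=k_0-\eta$, the function $e^{kt}L$ is nonincreasing and integrable, so $L\geq0$. With $k=k_0+\eta$ we then get $\delta\int_0^{+\infty}e^{kt}E\leq L(0)$, which contradicts the definition of $k_0$. Hence $k_0\geq k_*$.

\paragraph{Step 3. The exponent $k_*$.}
For $k\in(1,k_*]$, let $L_k$ be the function $L$ with $a=k/(\gamma+1)$ and $d=a(k-1)/2>0$. Then (\ref{Lk}) gives $L_k'+kL_k\leq-kd|u|^2$. As in Step 2, $L_k\geq0$ for $k<k_*$, and by continuity also for $k=k_*$. It follows that
$$L_{k_*}(t)\leq Ce^{-k_*t},\qquad\int_0^{+\infty}e^{k_*t}|u(t)|^2\,dt<+\infty.$$
Since $E\leq2L_{k_*}+C|u|^2$, we conclude that $E(t)\leq\int_{t-1}^tE\leq Ce^{-k_*t}$ for $t\geq1$. Thus $u$ is fast.

\subsubsection*{The case where $f\neq0$ for some admissible pair}

Fix an admissible pair $(N,T)$ with $N\geq N_0$ so large that (\ref{tail2}) holds with $m=\gamma+1$. Let $v(t)=S(t,A)f$. By (\ref{dec}), (\ref{low}) and (\ref{tail2}),
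\begin{equation}\label{uv}
|u-v|+|\Ah(u-v)|+|u'-v'|=O\big((\sigma/t)^{\gamma+1}\big).
\end{equation}
So it is enough to prove (\ref{slow}) with $v$ in place of $u$.

\paragraph{Step 1. Behaviour of $p$.}
The function $\bar b=|\Ah v|^{2\gamma}$ is positive on $[T,+\infty)$. We have $b/\bar b\to1$ by (\ref{uv}), and $\bar b'/\bar b\to0$ because $p\to0$ uniformly. By de l'H\^opital's rule,
$$\int_T^te^{h(s-t)}b(s)\,ds\sim\frac{\bar b(t)}h\quad(h>0),\qquad\int_T^te^{s-t}\bar b(s)^2\,ds\sim\bar b(t)^2.$$
We use the first relation in (\ref{pb}), and then both in (\ref{pint}). We obtain, uniformly in $\lambda\in[0,N]$,
\begin{equation}\label{pas}
p(t,\lambda)\leq C\lambda\bar b(t)\quad\text{for all }t\geq T,\qquad p(t,\lambda)=\lambda b(t)(1+o(1)).
\end{equation}

\paragraph{Step 2. Choice of $w$.}
Let $\nu^2$ be the minimum of the spectral support of $f$. If $\nu>0$, then (\ref{Sb}) gives $\bar b^2\leq Cbe^{-2\gamma\nu^2B}$ for large $t$. Thus $\bar b^2$ is integrable, and $Q(t,\lambda)$ converges uniformly to a bounded function $Q_\infty(\lambda)$. If $\nu=0$ we set $Q_\infty=0$. In both cases we define
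$$\varphi=\exp\big(B(T)A-Q_\infty(A)\big)f.$$
The measures $\mu_\varphi$ and $\mu_f$ have the same null sets. Let $w,\beta,\kappa,\ell$ be as in Lemma~\ref{l:par}, and define $\tau=\tau(t)$ by $\beta(\tau(t))=B(t)$. Then $\tau'=b/\kappa(\tau)$, and $\tau\to+\infty$ by (\ref{low}). By (\ref{Sf}),
$$v(t)=M(t,A)\,w(\tau(t)),\qquad M=\exp(p-Q+Q_\infty).$$
We claim that for every $j\geq0$
\begin{equation}\label{vw}
\ell(\tau)^j\big|A^{j+1/2}(v(t)-w(\tau))\big|=o\big(|\Ah w(\tau)|\big).
\end{equation}

If $\nu>0$, then $M\to1$ uniformly, and (\ref{vw}) follows from (\ref{mom}).

If $\nu=0$, then $\ell\to+\infty$. Since $M$ is bounded, we have $\bar b(t)\leq C\kappa(\tau(t))$. So (\ref{pas}) and (\ref{mom}) give, for large $t$,
$$Q(t,\lambda)\leq C\lambda^2\Big(1+\int_0^t\kappa(\tau(s))b(s)\,ds\Big)=C\lambda^2\Big(1+\int_0^{\tau}\kappa^2\Big)\leq C\lambda^2\ell(\tau).$$
Hence $|M-1|\leq o(1)+C\lambda^2\ell(\tau)$. By (\ref{mom}) with indices $j$ and $j+2$, the left-hand side of (\ref{vw}) is at most $(o(1)+C/\ell(\tau))|\Ah w(\tau)|$. This proves the claim.

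\paragraph{Step 3. Removing the change of time.}
From (\ref{vw}) with $j=0$ we get $\tau'\to1$, and so $\tau/t\to1$. Since $\kappa$ is decreasing and $\ell$ is nondecreasing, $\kappa(s)/\kappa(t)$ and $\ell(s)/\ell(t)$ tend to $1$ uniformly for $s$ between $t$ and $\tau$. Moreover, by (\ref{mom}),
$$\ell(s)^j|A^{j+1/2}w'(s)|=\frac{\ell(s)^{j+1}}s|A^{j+3/2}w(s)|\leq\frac Cs|\Ah w(s)|.$$
Integrating between $t$ and $\tau$, we see that (\ref{vw}) holds with $\tau$ replaced by $t$. The case $j=0$ is the first relation in (\ref{slow}).

Finally, $v'=-p(t,A)v$, $w'=-\kappa Aw$ and $b(t)/\kappa(t)\to1$. From (\ref{pas}), (\ref{mom}) and the case $j=1/2$ we obtain
$$|v'-w'|\leq\kappa|A(v-w)|+o(\kappa)|Av|=o\big(\kappa\,\ell^{-1/2}|\Ah w|\big)=o\big(t^{-1/2}|\Ah w|^{\gamma+1}\big).$$
Thus $u$ is slow.\qed

\subsection{Proof of Theorem \ref{t2}}

We keep the notation of the previous proof. Since $b/\kappa\to1$, the limit (\ref{tb}) follows from Lemma~\ref{l:par}.

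\paragraph{Statements 1 and 2.}
Let $\nu>0$. By Lemma~\ref{l:par},
$$\nu^2|w|^2\sim|\Ah w|^2\sim(2\gamma\nu^2t)^{-1/\gamma},\qquad tw'=-\ell Aw=-\frac w{2\gamma}+o(|w|).$$
The spectral support of $v-w$ lies in $[\nu^2,N]$, so $|v-w|\leq\nu^{-1}|\Ah(v-w)|$. Hence (\ref{slow}) and (\ref{uv}) give
\begin{equation}\label{xw}
x-t^{1/(2\gamma)}w\to0\ \text{ in }D(\Ah),\qquad y-t^{1+1/(2\gamma)}w'\to0\ \text{ in }H.
\end{equation}
This proves (\ref{norms}).

Let $\varphi_0=\Pi_{\{\nu^2\}}\varphi$, so that $e^{\nu^2\beta}w\to\varphi_0$. If $\varphi_0\neq0$, then $w/|w|\to\varphi_0/|\varphi_0|$ in every $D(A^\alpha)$, and
$$\big(e^{2\gamma\nu^2\beta}\big)'\to2\gamma\nu^2\big(\nu|\varphi_0|\big)^{2\gamma}.$$
Since $B(t)=\beta(\tau(t))$ and $\tau/t\to1$, we are in case (a). If $\varphi_0=0$, every weak limit point of $w/|w|$ is orthogonal to $\ker(A-\nu^2)$. It also belongs to this kernel, because $|(A-\nu^2)w|=o(|w|)$. So it is zero, and we are in case (b).

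An isolated point of the spectrum that lies in the support of $\mu_\varphi$ is an atom of $\mu_\varphi$. Since $\mu_\varphi(\{0\})=0$, statement 2 follows.

\paragraph{Statement 3.}
Here $\ep$ varies. For $\ep\leq1$, the energy inequality bounds $b$ by a constant that depends only on the data. The coefficient of the rescaled solution (\ref{scale}) is $\ep b(\ep t)$. So, for small $\ep$, the pair $(N_0,0)$ with $N_0=\nu_0^2+1$ is admissible for it. By (\ref{fg}), for $J\subseteq(0,N_0]$ we have
$$\Pi_Jf=\ep^{1/(2\gamma)}\big(\Pi_Ju_0+\ep\,q(0,A)^{-1}\Pi_Ju_1\big).$$
Hence $\Pi_Jf=0$ if $\Pi_Ju_0=\Pi_Ju_1=0$. Otherwise $R(J)=|\Pi_Ju_0|/|\Pi_Ju_1|\in[0,+\infty]$ is well defined and independent of $\ep$, and
\begin{equation}\label{ratio}
\Pi_Jf=0\quad\Longrightarrow\quad R(J)\in[\ep,4\ep/3].
\end{equation}
Let $J_\delta=(0,\nu_0^2+\delta]$ and $R_0=\liminf_{\delta\to0^+}R(J_\delta)$. If $\Pi_{J_\delta}f=0$ for some $\delta\in(0,1]$, the same holds for all smaller $\delta$, and so $R_0\in[\ep,4\ep/3]$. Whatever the value of $R_0\in[0,+\infty]$, this is false for all small $\ep$.

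Thus $f\neq0$, and the minimum of its spectral support is $\nu_0^2$. If $\nu_0>0$, then (\ref{ratio}) with $J=\{\nu_0^2\}$ shows that, for small $\ep$, $\Pi_Jf\neq0$ exactly when $(\Pi_Ju_0,\Pi_Ju_1)\neq(0,0)$. By (\ref{null}), these properties pass from $f$ to $\varphi$.\qed

\subsection{Proof of Theorem \ref{t3}}

The energy identities below are obtained by applying $\Pi_{[0,n]}$ to the equation and letting $n\to+\infty$.

\paragraph{Step 1. We prove that $b'/b\to0$.}
For large $t$ the function $b$ is of class $C^1$, and $b\geq c/t$. As in \cite{g11}, consider $G=|\Ah u'|^2/b+|Au|^2$, which satisfies
$$G'=-\Big(2+\frac{b'}b\Big)\frac{|\Ah u'|^2}b.$$
We have $\sigma'=\sigma_N'+2\langle AU_N,U_N'\rangle$. So Proposition~\ref{p:tail} gives, for every $m>0$,
\begin{equation}\label{bb}
|b'|/b\leq o(1)+C_mt^{-m-1}|Au|.
\end{equation}
If $|Au|$ is bounded, it follows that $G$ is eventually nonincreasing, and (\ref{growth}) holds.

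Now assume (\ref{growth}). After increasing $m$, there is a sequence $s_n\to+\infty$ with $G(s_n)\leq s_n^{2m}$. Fix a large $n$. On any interval $[s_n,t]$ where $G\leq4s_n^{2m}$, inequality (\ref{bb}) gives $|b'|/b\leq1$, so $G$ is nonincreasing there. By continuity, $G\leq s_n^{2m}$ on $[s_n,+\infty)$. Using (\ref{bb}) again we get $b'/b\to0$.

\paragraph{Step 2. High frequencies.}
Let $Z=\Ah U_N$ and $L=|Z'|^2+b|\Ah Z|^2+\langle Z,Z'\rangle+|Z|^2/2$. As in the proof of (\ref{tail}), for large $t$ we have
$$L'=-|Z'|^2-(b-b')|\Ah Z|^2\leq-\frac{Nb}4L,\qquad L\geq\frac12|Z'|^2+b|\Ah Z|^2.$$
By (\ref{low}) and $b\geq c/t$, we can fix $N$ so large that
\begin{equation}\label{tail3}
|AU_N|+|\Ah U_N'|+|U_N''|=O\big(t^{-3-1/(2\gamma)}\big),
\end{equation}
where $U_N''$ is estimated through the equation. We may also assume that $w=\Pi_{[0,N]}w$. On the range of $\Pi_{[0,N]}$ the norms of all the spaces $D(A^\alpha)$ are equivalent. Hence (\ref{tail3}), (\ref{xw}) and Theorem~\ref{t2} give all the claims except (\ref{second}).

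\paragraph{Step 3. The second derivative.}
We now have $tb'/b=2\gamma\langle Ax,y\rangle/|\Ah x|^2\to-1$, $tb\to1/(2\gamma\nu^2)$ and $(A-\nu^2)x\to0$. Let $a=(2\gamma+1)/(4\gamma^2)$. Differentiating the equation for $V_N$ we find
$$V_N'''+V_N''=-b'AV_N-bAV_N'=at^{-2}u+o\big(t^{-2-1/(2\gamma)}\big).$$
Since $(t^{-2}u)'=O(t^{-3-1/(2\gamma)})$, the function $z=V_N''-at^{-2}u$ satisfies $z'+z=o(t^{-2-1/(2\gamma)})$. Hence $z=o(t^{-2-1/(2\gamma)})$. Together with (\ref{tail3}), this proves (\ref{second}).\qed

\subsection{Proof of Theorem \ref{t4}}

\paragraph{Existence and regularity.}
This part follows the classical argument for analytic data (see \cite{as,ds}). Any solution can be written as $u=Y_0(t,A)u_0+Y_1(t,A)u_1$, where $Y_0,Y_1$ correspond to its own coefficient $b$. By statement 2 of Lemma~\ref{l:cds}, on each compact interval of existence $u$ is strong, and $u,u'$ take values in $\mathcal D=D(\exp(r\Ah/2))$.

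Let $a=1+((\gamma+1)E(0))^{\gamma/(\gamma+1)}$ and $\delta=r/(2\sqrt a)$. By the previous remark, global existence follows by iteration if all data in $\mathcal D$ with energy at most $E(0)$ have a strong solution on $[0,\delta]$.

Project such data by $\Pi_{[0,n]}$. The problem becomes a locally Lipschitz ordinary differential equation. By the energy identity its solution $u^n$ is global, with coefficient $b_n\leq a$. By statement 1 of Lemma~\ref{l:cds}, the functions $Y_i,Y_i'$ relative to $b_n$ are bounded on $[0,\delta]$ by $C\sqrt{1+\lambda}\,e^{r\sqrt\lambda/4}$. So the functions $|\Ah u^n|^2$ are equi-Lipschitz, and a subsequence of $b_n$ converges uniformly. The corresponding $Y_i$ converge in $C^1$ for each $\lambda$. By dominated convergence, $u^n$ tends along this subsequence to a strong solution.

\paragraph{Slow solutions.}
We apply statement 3 of Lemma~\ref{l:cds} with $a(t)=\sigma_N(t)^\gamma$. This function is eventually nonincreasing by (\ref{low}). Since $0\leq b-a\leq C\rho_N^{\min\{\gamma,1\}}$, estimate (\ref{tail2}) shows that, for large $N$, $|a-b|/\sqrt a$ is integrable at infinity and $a\sim b\geq c/t$. Hence $|\Ah u'|$ and $t^{-1/2}|Au|$ are bounded for large $t$, and (\ref{growth}) holds.

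\paragraph{Fast solutions.}
By (\ref{fast}) we have $b\leq a(t):=Ce^{-ht}$ for some $h>0$. Statement 3 of Lemma~\ref{l:cds} gives $|A^\alpha u|\leq C_\alpha e^{ht/2}$ for all $\alpha\geq1/2$.

Suppose that $|u|=O(e^{-\eta t})$ for some $\eta\in(0,1)$, which is true for small $\eta$. By interpolation, $|A^\alpha u|=O(e^{-\eta't})$ for all $\alpha\geq0$ and all $\eta'<\eta$. Therefore
$$\big|(e^tA^\alpha u')'\big|=e^tb\,|A^{\alpha+1}u|=O\big(e^{(1-\eta-h/2)t}\big).$$
If $\eta+h/2\leq1$, we deduce that $u'$ and $u=-\int_t^{+\infty}u'$ are $O(e^{-(\eta+h/4)t})$, and we repeat the argument with $\eta+h/4$. After finitely many steps we have $\eta+h/2>1$. Then $e^tu'$ converges in every $D(A^\alpha)$ to some vector $-g$, and $e^tu\to g$. In particular (\ref{growth}) holds. Finally $e^{2t}E\to|g|^2$, so $g\neq0$ by (\ref{fast}).\qed

\subsection{Proof of Theorem \ref{t5}}

We construct on a short interval $[0,\delta]$ a solution of the backward problem
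\begin{equation}\label{zeq}
z''-z'+|\Ah z|^{2\gamma}Az=0,\qquad z(0)=0,\quad z'(0)=v,
\end{equation}
and then we take $T=\delta$ and $u(t)=z(\delta-t)$.

\paragraph{Step 1. Choice of $v$.}
Since $A$ is unbounded, there are powers of two $2\leq\lambda_1<\lambda_2<\dots$ and unit vectors $e_k$ in the range of $\Pi_{[\lambda_k,2\lambda_k)}$. We set
$$v=c_0\sum_{k\geq1}k\,\lambda_k^{-(1+\omega)/2}e_k,$$
where $c_0>0$ is chosen so that $|\Ah v|=1$. Since $\lambda_k\geq2^k$, we have
\begin{equation}\label{vreg}
\int(1+\lambda)^s\,d\mu_v(\lambda)<+\infty\qquad\text{for every }s<1+\omega.
\end{equation}

\paragraph{Step 2. A priori estimate.}
Let $z_n$ solve (\ref{zeq}) with $v_n=\Pi_{[0,n]}v$ in place of $v$. This is a locally Lipschitz ordinary differential equation whose energy grows at most exponentially, so $z_n$ is global. Let $\varsigma_n=|\Ah z_n|^2$, and take $n$ so large that $|\Ah v_n|^2\geq7/8$. Since $\varsigma_n'(t)/(2t)\to|\Ah v_n|^2$ as $t\to0^+$, the inequalities
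\begin{equation}\label{boot}
t\leq\varsigma_n'(t)\leq3t
\end{equation}
hold near $t=0$.

As long as they hold and $t\leq\min\{1,\gamma/6\}$, we have $z_n=Y_n(t,A)v_n$, where $Y_n$ is as in Lemma~\ref{l:deg} with $\sigma=\varsigma_n$. Thus $\varsigma_n'=2\int_{[0,n]}\lambda Y_nY_n'\,d\mu_v$. For $\Lambda\geq1$ and $t\leq t_\Lambda$, estimates (\ref{d1}) and (\ref{d3}) give
$$\Big|\frac{\varsigma_n'(t)}{2t}-|\Ah v_n|^2\Big|\leq C\big(t+\Lambda t^{2\gamma+2}\big)+C\int_{(\Lambda,+\infty)}\lambda^{1+\omega/2}\,d\mu_v,$$
where $C$ depends only on $\gamma$. By (\ref{vreg}) we can choose first $\Lambda$, and then $\delta\leq\min\{1,\gamma/6,t_\Lambda\}$, so that the right-hand side is at most $1/8$ for $t\leq\delta$. These choices do not depend on $n$. We obtain $3t/2\leq\varsigma_n'\leq9t/4$, which is strictly stronger than (\ref{boot}). By continuity, (\ref{boot}) holds on the whole of $[0,\delta]$.

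\paragraph{Step 3. Passing to the limit.}
A subsequence of $\varsigma_n$ converges uniformly to a function $\varsigma$ with $t^2/2\leq\varsigma\leq3t^2/2$. For each $\lambda$, the corresponding $Y_n$ converge in $C^1$ to the solution $Y$ of (\ref{back}) with $b=\varsigma^\gamma$. Hence $Y$ satisfies (\ref{d1})--(\ref{d3}). Let $z(t)=Y(t,A)v$. By (\ref{d3}) and dominated convergence, $|\Ah z|^2=\varsigma$.

For $t$ in a compact subset of $(0,\delta]$, estimates (\ref{d1}) and (\ref{d2}) give
$$(1+\lambda)^2Y^2+(1+\lambda)|Y'|^2\leq C(1+\lambda)^{1+\omega-\eta/(2\gamma+2)}.$$
The right-hand side is $\mu_v$-integrable by (\ref{vreg}). So on $(0,\delta]$ the function $z$ is continuous in $D(A)$, is of class $C^1$ in $D(\Ah)$, and is a strong solution of the equation in (\ref{zeq}).

\paragraph{Step 4. Conclusion.}
Let $s_k=\theta t_{\lambda_k}$, where $\theta>0$ is small and fixed. By (\ref{d1}), for large $k$ we have $Y(s_k,\lambda)\geq s_k/2$ for all $\lambda\in[\lambda_k,2\lambda_k)$. Hence
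$$|Az(s_k)|^2\geq c\,\lambda_k^2\,t_{\lambda_k}^2\,k^2\lambda_k^{-1-\omega}=c\,k^2.$$
Since $s_k\to0$, the function $u(t)=z(\delta-t)$ has the required behaviour as $t\to\delta^-$.

Suppose that $\widehat u$ is a global strong solution with the same data, let $\widehat b$ be its coefficient, and let $\zeta=u-\widehat u$. Then $\zeta''+\zeta'+bA\zeta=(\widehat b-b)A\widehat u$, where now $b=|\Ah u|^{2\gamma}$. On compact subsets of $[0,\delta)$ the function $b$ is $C^1$ and bounded away from zero, so $|\widehat b-b|\leq C|\Ah\zeta|$. Gronwall's lemma applied to $|\zeta'|^2+b|\Ah\zeta|^2$ gives $\widehat u=u$ on $[0,\delta)$. This contradicts the boundedness of $|A\widehat u|$ on $[0,\delta]$.\qed

\subsection{Proof of Proposition \ref{p:ex}}

Define the real number $d$ by $k=4(\gamma+1)/(2\gamma+2+\gamma d)$. The condition $k\in(k_*,2)$ means that $d\in(0,2/\gamma)$. Let $H=L^2((0,1),r^{d-1}dr)$. Let $A=-\partial_r^2-(d-1)r^{-1}\partial_r$ be the operator associated with the form $\int_0^1u_r^2\,r^{d-1}dr$, defined on all functions for which it is finite and $u(1)=0$. Its Green function is $\int_{\max\{r,s\}}^1\xi^{1-d}d\xi$, which has finite trace. So $A$ is coercive with compact resolvent.

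We set
$$h=\frac12+\frac1{2\gamma}-\frac d4>\frac12,\qquad\theta=\frac1{2h+d},\qquad R(t)=e^{-\theta t},\qquad Z=(R(t)^2-r^2)_+.$$
For every complex $\alpha$ with $\operatorname{Re}\alpha>2$, a direct computation gives
$$\big(\partial_t^2+\partial_t+\theta^2R^2A\big)Z^\alpha=2\theta\alpha\big(\theta(2\alpha+d)-1\big)R^2Z^{\alpha-1}.$$
Test this identity against smooth functions that have compact support in $t$, are constant in $r$ near $r=0$, and vanish at $r=1$; at fixed time, such functions are dense in $D(\Ah)$. The resulting weak form involves only first derivatives of $Z^\alpha$, so it is analytic in $\alpha$ for $\operatorname{Re}\alpha>0$. It therefore holds for $\alpha=h$, where the right-hand side vanishes.

Since $h>1/2$, the function $u=c_1Z^h$ is continuous in $D(\Ah)$ and of class $C^1$ in $H$. By scaling, $\sigma(t)$ is a multiple of $R^{4h-2+d}=R^{2/\gamma}$. So we can choose $c_1>0$ such that $b=\theta^2R^2$, and then $u$ is a weak solution of (\ref{eq}).

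It remains to check (\ref{ei}). We have
$$\frac{b\sigma}{|u'|^2}=\frac{\int_0^1(1-s^2)^{2h-2}s^{d+1}\,ds}{\int_0^1(1-s^2)^{2h-2}s^{d-1}\,ds}=\frac d{4h-2+d}=\frac{\gamma d}2.$$
Hence $E=2|u'|^2/k$. Moreover $E$ is a multiple of $R^{2(\gamma+1)/\gamma}=e^{-kt}$. So $E'=-kE=-2|u'|^2$, and $u$ is an energy solution.

The solution is strong if $h>3/2$, that is if $\gamma(d+4)<2$. For $\gamma<1/2$ this holds when $d$ is small, that is when $k$ is close to $2$. Finally, if $d$ is an integer, a multiple of the radial function $Z^h$ solves (\ref{pde}) with $\ep=1$ in every open subset of $\re^d$ that contains the unit ball.\qed

\end{document}
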